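\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\B}{\mathcal B}
\newcommand{\bB}{\mathbf B}
\newcommand{\M}{\mathcal M}
\newcommand{\e}{\mathbf e}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Duality for Nonlinear Real Reductive Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

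In this paper we prove Vogan's character multiplicity duality for every two-fold cover of a real reductive linear group. We also prove it for most covers of higher degree, and show by an example that it does not hold for all of them.

Let $G$ be a real reductive group in Harish-Chandra's class, and let $\B$ be a block of representations of $G$ with regular infinitesimal character. Its standard modules $\pi(\gamma)$ and irreducible modules $\overline\pi(\gamma)$ are related in the Grothendieck group by
\begin{equation}\label{e:mM}
[\pi(\delta)]=\sum_\gamma m(\gamma,\delta)[\overline\pi(\gamma)],\qquad
[\overline\pi(\delta)]=\sum_\gamma M(\gamma,\delta)[\pi(\gamma)].
\end{equation}
As in \cite[Section 4]{AT}, a block $\B'$ of another group is {\it dual} to $\B$ if there are a bijection $\gamma\mapsto\gamma'$ and signs $\epsilon(\gamma)$ with
$m(\gamma,\delta)=\epsilon(\gamma)\epsilon(\delta)M(\delta',\gamma')$.

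Vogan \cite{V4} showed that every such block of a linear group has a dual. For nonlinear groups, Renard and Trapa treated the metaplectic group \cite{RT1} and type $A$ \cite{RT2}. Adams and Trapa \cite{AT} treated all admissible two-fold covers of simply laced groups, and discussed $G_2$. Crofts \cite{C} treated $\widetilde{Spin}(p,q)$ in even rank at certain half-integral infinitesimal characters, and reported a computer verification for $F_4$. As is stressed in \cite{AT}, results for simple groups do not imply the result for reductive groups.

Let $\mathfrak s$ be a simple ideal of the Lie algebra of $G$, and let $S$ be the corresponding real form of a simply connected complex group. The cyclic group $\pi_1(S)$ acts on the modules in $\B$ by characters, all of the same order. We call this the {\it order} of $\B$ on $\mathfrak s$. It is $1$ or $2$ unless $\mathfrak s$ is Hermitian. The main result is the following.

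\begin{theorem}\label{t:main}
Let $G$ be a real reductive group in Harish-Chandra's class, and let $\B$ be a block with regular infinitesimal character. Assume $\B$ has order at most two on every simple ideal isomorphic to $\mathfrak{sp}(2n,\R)$ or $\mathfrak{so}(2,2n-1)$, $n\ge2$. Then $\B$ is dual to a block of genuine representations of a two-fold cover of a real reductive linear group.
\end{theorem}

\begin{corollary}
Every block with regular infinitesimal character of a two-fold cover of a real reductive linear group is dual to a block of another such cover.
\end{corollary}

There is no condition here on the root system, on admissibility of the cover, on the component group, or on integrality. For simply laced groups the theorem applies to all finite covers. It is natural to ask whether its one hypothesis can be removed. It cannot, even though the definition of duality is purely numerical and allows any dual group.

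\begin{theorem}\label{t:counter}
Let $G$ be a finite connected cover of $Sp(4,\R)$, and let $\B$ be the block of a holomorphic discrete series representation of order at least three. Then no block of any group in Harish-Chandra's class is dual to $\B$.
\end{theorem}

The same block occurs for covers of $Sp(2n,\R)$ for every $n\ge2$ (Remark \ref{r:sp}). We do not decide what happens in order at least three for $\mathfrak{so}(2,2n-1)$ with $n\ge3$, and we do not treat singular infinitesimal character.

The outline of the proof comes from \cite{V4} and \cite{RT2}: a bijection that reverses Cayley transforms gives a duality of Hecke modules, and hence of multiplicities. Section \ref{s:hecke} proves this for all groups in Harish-Chandra's class. The main new ingredient is an equivariant form of duality (Section \ref{s:disc}). It is compatible with products and with arbitrary component groups, and so it does reduce the problem to simple groups. Section \ref{s:red} reduces to special infinitesimal characters, and Section \ref{s:dual} constructs the duals. There we use the theorems of \cite{V4} and \cite{AT}; the rest is proved directly. Theorem \ref{t:counter} is proved in Section \ref{s:example}.

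\section{Notation and structure theory}

Fix a Cartan involution $\theta$ of $G$, and write $K=G^\theta$ and $\g=\mathfrak k+\mathfrak p$ for the complexified Lie algebra. A {\it real reductive linear group} is a group in Harish-Chandra's class with a faithful finite-dimensional representation and abelian Cartan subgroups. Let $\Delta\supset\Delta^+$, $W$ and $R$ be the abstract root system, Weyl group and root lattice. The integral roots of $\lambda$ are $\Delta(\lambda)$, with Weyl group $W(\lambda)$. In a simply laced factor all roots are called long. We put $\e(x)=\exp(\pi\sqrt{-1}\,x)$.

Blocks are the classes of the equivalence relation generated by $m(\gamma,\delta)\neq0$; see \cite[9.2.10]{V2} and \cite[Section 7]{AT}. The imaginary part of an infinitesimal character defines a real parabolic subgroup $LN$. Induction from $L$ identifies the standard and irreducible modules of $\B$ with those of a block of $L$ (\cite[Section 3]{SV}, \cite[Chapter XVI]{K}), and a twist by a character of $L$ makes its infinitesimal character real. The orders for $L$ divide those for $G$. So {\it we assume all infinitesimal characters are real}.

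For a real or noncompact imaginary root $\alpha$, let $m_\alpha$ be the rotation by $\pi$ in the corresponding cover of $SL(2,\R)$. We use the following facts (\cite{A}, \cite[Section 5]{RT2}).
\begin{equation}\label{e:meta}
\begin{minipage}{0.85\textwidth}
If $\alpha$ is long, $m_\alpha^2$ generates $\pi_1(S)$. If $\alpha$ is short and the order is two, $m_\alpha^2$ acts by $-1$ in type $G_2$ and by $1$ otherwise.
\end{minipage}
\end{equation}

Every component of the group of real points of the adjoint group of $\mathfrak s$ contains an element of order at most two of a maximal split torus \cite{M}. Choose a group $E(\mathfrak s)$ of such elements which maps isomorphically onto the component group. It commutes with $\theta$ and acts on every connected cover $\widetilde S$ of $S$.

\begin{lemma}\label{l:free}
Let $\zeta$ be a character of the center of $\widetilde S$. Suppose its order on $\pi_1(S)$ is at least three, or is two and $\mathfrak s$ is simply laced. Then $\zeta$ has trivial stabilizer in $E(\mathfrak s)$.
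\end{lemma}

\begin{proof}
In the first case $\mathfrak s$ is Hermitian, and a nontrivial element of $E(\mathfrak s)$ inverts $\pi_1(S)$. In the second case we may take $\widetilde S$ to be the two-fold cover. For an admissible two-fold cover of a simply laced real reductive linear group, the center of a Cartan subgroup is generated by its identity component and the center of the group \cite[Proposition 4.7]{AH}. Let $H$ be the most split Cartan subgroup of $\widetilde S$, and suppose $e$ fixes $\zeta$. Then $e$ centralizes $Z(H)$, so $eh$ centralizes $H$ for some $h\in H$. The same result, applied to $\widetilde S\rtimes\langle e\rangle$, gives $\Ad(eh)\in\Ad(\widetilde S)$. Hence $e=1$.
\end{proof}

\section{Cross Action and Cayley Transforms}\label{s:cross}

Consider quadruples $(H,\Gamma,\lambda,\Delta^+)$ in which $H$ is a $\theta$-stable Cartan subgroup, $\Delta^+$ is a positive system, and $\Gamma$ is an irreducible representation of $H$ with differential $\lambda+\varrho$. Here $\varrho=\rho_i-2\rho_{i,c}$ is formed from the positive imaginary and compact imaginary roots. A {\it parameter} $\gamma$ is such a quadruple, up to $K$-conjugacy and the twists $(\Gamma\otimes e^\beta,\lambda+\beta)$ with $\beta\in R$.

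A parameter defines an involution $\theta_\gamma$ of $\Delta$, a class $[\lambda]$ modulo $R$, and a $K_\C$-orbit $Q_\gamma$ on the flag variety. The parameters with given $[\lambda]$ are the Langlands parameters at any dominant regular representative of $[\lambda]$. They correspond to irreducible equivariant twisted local systems on orbits. The $!$-extension has the character of $\pi(\gamma)$, and the intermediate extension gives $\overline\pi(\gamma)$ \cite{HMSW,V3}.

The {\it cross action} $w\times\gamma$ replaces $\Delta^+$ by $w^{-1}\Delta^+$ and twists $\Gamma$ by the change in $\varrho$. It conjugates $\theta_\gamma$ by $w$ and takes $[\lambda]$ to $w[\lambda]$. The stabilizer of $[\lambda]$ is $W(\lambda)$.

Let $\alpha$ be a noncompact root which is simple among the positive imaginary roots, and let $H^\alpha$ be the Cayley transform of $H$. Then $c^\alpha\gamma$ is the set of parameters $(H^\alpha,\Gamma',\lambda,\Delta^+)$ such that $\Gamma$ and $\Gamma'$ have a common constituent on $H\cap H^\alpha$. We extend this to all noncompact imaginary roots by $c^{w\alpha}(w\times\gamma)=w\times c^\alpha\gamma$. This is consistent because the changes in $\varrho$ for $H$ and $H^\alpha$ agree on $H\cap H^\alpha$. Write $c_\alpha$ for the inverse relation.

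A real root $\alpha$ is a {\it parity root} if $c_\alpha\gamma$ is nonempty. Equivalently \cite{SV,RT2},
\begin{equation}\label{e:parity}
\Gamma(m_\alpha)\text{ has an eigenvalue }-(-1)^{d(\alpha)}\e(\pm\pair\lambda{\alpha^\vee}).
\end{equation}
Here $d(\alpha)$ is the number of sets $\{\pm\beta,\pm\theta\beta\}$ with $\theta\beta=s_\alpha\beta$ and $\pair\beta{\alpha^\vee}$ odd; see \cite[Section 9]{AT}. Noncompact imaginary roots and parity roots are called {\it Cayley roots}.

Suppose $\alpha$ is a short root in type $B$, $C$ or $F_4$. Then $d(\alpha)$ counts the subsystems of type $A_2$ through $\alpha$ which are fixed pointwise by $s_\alpha\theta$. If $-s_\alpha\theta$ lies in the Weyl group, each component of the fixed root system has $-1$ in its Weyl group. Its short roots then form factors $A_1$ and $D_k$. Hence
\begin{equation}\label{e:even}
d(\alpha)\text{ is even if $\alpha$ is short and }-\theta\in W.
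\end{equation}
The same holds inside any subsystem whose Weyl group contains $-\theta$.

By the cross action, a $\theta$-stable parabolic subsystem can be made standard. The types of its roots and their Cayley transforms are then computed on a fiber of the map to a partial flag variety, that is, in a group with that root system. The next two lemmas are proved in this way.

\begin{lemma}\label{l:rank1}
\begin{enumerate}
\item[(a)] Compact roots are integral. The reflection in a compact root, or in an integral real nonparity root, fixes $\gamma$.
\item[(b)] The Cayley transforms by an integral root $\alpha$ come in triples: two parameters interchanged by $s_\alpha$, each joined to a third.
\item[(c)] The Cayley transform by a nonintegral root is a bijection.
\end{enumerate}
\end{lemma}

\begin{proof}
The compact case takes place in $SU(2)$. Otherwise let $\alpha$ be simple, and let $T_1$ be the subgroup of $H^\alpha\cap K$ acting trivially on the fiber $\mathbb P^1$. It has index at most two, and any other element interchanges $0$ and $\infty$. An irreducible representation $\sigma$ of $T_1$ gives a twisted local system on $\C^\times$. With $n=\pair{\lambda-\rho}{\alpha^\vee}$, this extends over one of $0,\infty$ if $\sigma(m_\alpha)=\e(n)$, and over the other if $\sigma(m_\alpha)=\e(-n)$. The two conditions coincide if $n\in\Z$ and are incompatible otherwise. Now apply Clifford theory for a subgroup of index two.
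\end{proof}

\begin{lemma}\label{l:rank2}
Let $\Psi$ be a $\theta$-stable parabolic subsystem of rank two.
\begin{enumerate}
\item[(a)] If $\Psi=\{\pm\alpha,\pm\beta\}$ has no complex roots, a Cayley transform by $\alpha$ does not change the type of $\beta$. Nonintegral Cayley transforms by $\alpha$ and $\beta$ commute.
\item[(b)] If $\Psi=\{\pm\alpha,\pm\theta\alpha\}$ and $\alpha$ is integral, then $\theta\alpha$ is integral and $s_\alpha s_{\theta\alpha}\times\gamma=\gamma$.
\item[(c)] If $\Psi$ has type $A_2$ and contains an integral complex root $\alpha$ with $\alpha-\theta\alpha\in\Psi$, then $\alpha-\theta\alpha$ is a parity root.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) the two root subgroups commute, and (b) takes place in $SL(2,\C)$. In (c) the group is a cover of $SU(2,1)$, whose Cartan subgroups are connected, so the parameter is determined by $\lambda$. Taking $\alpha$ to be the compact root, $\lambda$ is also a discrete series parameter of the universal cover. Our parameter is therefore the Cayley transform of that one.
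\end{proof}

\begin{definition}
A {\it system} $(\bB,\Phi)$ consists of a finite set $\bB$ of parameters and a subset $\Phi\subset\Delta$ stable under its own reflections. We require that $\bB$ be closed under $W(\Phi)$ and under Cayley transforms in both directions. We also require, for each $\gamma\in\bB$, that $\Phi$ be $\theta_\gamma$-stable and contain all integral roots and all Cayley roots. The system is {\it connected} if these operations generate $\bB$ from one element. Write $\bB_\lambda$ for the elements with a given $[\lambda]$.
\end{definition}

In a system, ``simple'' means simple for $\Phi^+=\Phi\cap\Delta^+$. A simple root $\alpha$ is an {\it ascent} for $\gamma$ if it is noncompact imaginary, or complex with $\theta_\gamma\alpha>0$. It is a {\it descent} if it is a parity root, or complex with $\theta_\gamma\alpha<0$. The length
$$
l(\gamma)=\tfrac12\,|\{\alpha\in\Phi^+:\theta_\gamma\alpha<0\}|+\tfrac12\dim\h^{-\theta_\gamma}
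$$
increases by one under the Cayley transform or complex reflection at an ascent. On a connected system we shift it by a constant to make it integral.

\begin{definition}
An {\it isomorphism} of systems is a bijection $\bB\to\bB'$, together with an isomorphism of Coxeter systems $W(\Phi)\simeq W(\Phi')$, which respects the cross action and the integrality, types and Cayley transforms of simple roots. An {\it anti-isomorphism} is defined in the same way, except that it reverses Cayley transforms. It interchanges real with imaginary, parity with noncompact, and complex ascents with complex descents.
\end{definition}

The group $W(\lambda)$ is determined by the integrality of the simple roots along a $W(\Phi)$-orbit. So either kind of map respects the partition of a connected system into the sets $\bB_\lambda$.

\section{Hecke Modules and Duality}\label{s:hecke}

Let $\M$ be the free $\Z[v,v^{-1}]$-module with basis $a_\gamma$ indexed by the parameters. We interpret it by equivariant twisted mixed Hodge modules on the flag variety; see \cite{DV1}, and \cite{DV2} for nonlinear groups. Give the intermediate extension attached to $\gamma$ weight zero, and call its class $C_\gamma$. Let $a_\gamma$ be the class of the $!$-extension, and let $v$ record a drop of one in weight. Then
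\begin{equation}\label{e:triangular}
C_\delta\in a_\delta+\sum_\gamma v\Z[v]a_\gamma ,
\end{equation}
and setting $v=1$ recovers \eqref{e:mM}.

Hermitian duality induces an involution $D$, semilinear for $\overline v=v^{-1}$, which fixes each $C_\delta$. A $D$-invariant element of $\sum v\Z[v]a_\gamma$ is zero, so $D$ and \eqref{e:triangular} determine $C_\delta$. The element $Da_\delta=\sum R_{\gamma\delta}a_\gamma$ is the class of the $*$-extension. Thus $R_{\delta\delta}=1$, and any other $\gamma$ which occurs has $Q_\gamma$ in the boundary of $Q_\delta$.

Fix a system and a simple root $\alpha$, with reflection $s$. Write $\gamma\prec\delta$ if $\delta\in c^\alpha\gamma$, or if $\alpha$ is an integral complex ascent for $\gamma$ and $\delta=s\times\gamma$. Put
$$
b_\delta=a_\delta-v\sum_{\gamma\prec\delta}a_\gamma .
$$

\begin{proposition}\label{p:theta}
There is a linear operator $\Theta_\alpha$ which commutes with $D$ and acts as follows. If $\alpha$ is integral for $\gamma$, then
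$$
\Theta_\alpha b_\gamma=
\begin{cases}
-(v+v^{-1})b_\gamma&\text{if $\alpha$ is compact or a descent,}\\
\sum_{\gamma\prec\delta}b_\delta&\text{otherwise.}
\end{cases}
$$
If $\alpha$ is nonintegral and $\gamma\prec\delta$, then $\Theta_\alpha b_\gamma=b_{s\times\delta}$ and $\Theta_\alpha b_\delta=b_{s\times\gamma}$. If $\alpha$ is nonintegral and not a Cayley root, then $\Theta_\alpha a_\gamma=a_{s\times\gamma}$.
\end{proposition}

\begin{proof}
These are the operators of \cite{LV} and \cite{RT2}; we indicate why they exist in the present generality. First let $\Phi=\Delta$, and let $p$ be the $\mathbb P^1$-fibration attached to $\alpha$. In the integral case use $p^*p_*[1]$. In the nonintegral case use the intertwining functor, which is an exact equivalence given by a clean rank one kernel. Both commute with duality, once normalized to preserve weights.

By base change the formulas are checked on a fiber of $p$, where $b_\gamma$ is the intermediate extension. In the integral case this is constant, or supported at points, or acyclic, which gives the first formula. In the nonintegral case the functor exchanges the module supported at a point with the local system on its complement. For a nonparity root it gives the cohomology of a rank one system on $\mathbb P^1$ minus three points, with nontrivial monodromy at each. This is one-dimensional and pure. The resulting parameters are the ones stated, since at $v=1$ the functor is coherent continuation \cite[Section 4]{V1}.

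For general $\Phi$, choose $w\in W$ with $w\Phi^+\subset\Delta^+$ and $w\alpha$ simple in $\Delta$. A reduced expression for $w$ crosses only walls outside $\Phi$, and these are neither integral nor Cayley. The corresponding product of operators takes $a_\gamma$ to $a_{w\times\gamma}$ for $\gamma\in\bB$. Conjugate $\Theta_{w\alpha}$ by this product.
\end{proof}

We now show that these operators determine $D$. The argument is modeled on the recursion of \cite{V3}.

\begin{definition}
Let $\gamma,\delta\in\bB_\lambda$. Let $J$ be the set of simple roots which are real for $\delta$, and let $I\subset J$ consist of those which are imaginary for $\gamma$. The pair $(\gamma,\delta)$ is {\it terminal} if the following hold.
\begin{enumerate}
\item[(a)] $\delta$ has no complex descent, and $\gamma$ has no complex ascent in $J$.
\item[(b)] Each root of $I$ is integral, and is noncompact for $\gamma$ if and only if it is nonparity for $\delta$.
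\item[(c)] Condition (b) also holds for $(s_\beta\times\gamma,\delta)$ and $(\gamma,s_\beta\times\delta)$, for all $\beta\in I$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{l:terminal}
Let $F$ be a nonzero semilinear endomorphism of the span of $\bB$ which preserves $[\lambda]$ and commutes with all $\Theta_\alpha$. Then $F_{\gamma\delta}\ne0$ for some terminal pair.
\end{lemma}

\begin{proof}
Among the pairs with $F_{\gamma\delta}\ne0$, take those with $l(\delta)$ minimal, and among these take those with $l(\gamma)$ maximal. Call them extremal. Since $Fa_\delta\ne0$, the element $a_\delta$ is not generated by shorter elements under the operators. Hence every descent $\alpha$ of $\delta$ is an integral parity root with $s_\alpha\times\delta\neq\delta$, and $Fa_{s_\alpha\times\delta}=-Fa_\delta$. Now let $\alpha\in J$, and put $s=s_\alpha$.

Suppose $\alpha$ is nonintegral. Then $\Theta_\alpha Fa_\delta=Fa_{s\times\delta}$. If $\alpha$ were an ascent for $\gamma$, an element of length $l(\gamma)+1$ would occur here with coefficient $F_{\gamma\delta}$, contrary to extremality. In particular $\alpha\notin I$.

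Suppose $\alpha$ is a parity root for $\delta$. Then $Fa_\delta=Fb_\delta$ is an eigenvector of $\Theta_\alpha$ with eigenvalue $-(v+v^{-1})$. So it is a combination of those $b_\eta$ for which $\alpha$ is compact or a descent. If $\alpha$ were an ascent for $\gamma$, we would have $F_{\gamma\delta}=-v\sum_{\gamma\prec\eta}F_{\eta\delta}=0$.

Suppose $\alpha$ is integral and nonparity for $\delta$. Then $\Theta_\alpha Fa_\delta=0$, so $\alpha$ is not compact for $\gamma$. If $\gamma\prec\eta$, the coefficient of $a_\eta$ gives $\sum_{\gamma_1\prec\eta}F_{\gamma_1\delta}=0$. This sum must have two terms. So $\alpha$ is noncompact for $\gamma$, and $F_{s\times\gamma,\delta}=-F_{\gamma\delta}$.

Thus extremal pairs satisfy (a) and (b). They are permuted by the moves in (c), so they satisfy (c).
\end{proof}

\begin{lemma}\label{l:vanish}
If $(\gamma,\delta)$ is terminal and $\gamma\ne\delta$, then $R_{\gamma\delta}=0$. If $(\bB',\Phi')$ is anti-isomorphic to $(\bB,\Phi)$, then also $R'_{\delta'\gamma'}=0$.
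\end{lemma}

\begin{proof}
Recall the following facts about orbits \cite{V3}. If a parameter has no complex descent in $\Delta$, its real roots are spanned by simple roots, and its orbit lies over a closed orbit in the corresponding partial flag variety. If it has no complex ascent, the same holds with ``imaginary'' and ``open''. In either case the coefficients $R$ for parameters over that orbit can be computed in the Levi subgroup.

Crossing walls outside $\Phi$ does not change $R_{\gamma\delta}$. By doing so we can arrange that $\delta$ has no complex descent in $\Delta$. Crossing further walls which are real for $\delta$, we can arrange that none of its real simple roots in $\Delta$ is a complex ascent for $\gamma$. Suppose $R_{\gamma\delta}\ne0$. Then we may pass to the Levi subgroup of the real roots of $\delta$, and inside it to the Levi subgroup of the imaginary roots of $\gamma$. All imaginary roots lie in $\Phi$, so this last group has simple roots $I$.

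Similarly, arrange that $\delta'$ has no complex ascent in $\Delta'$. Its imaginary roots are then spanned by $J$. If $R'_{\delta'\gamma'}\ne0$, we may pass to the Levi subgroup of $J$, and inside it to that of $I$, which spans the real roots of $\gamma'$ there.

In both cases we reach a split group with simple roots $I$, a discrete series parameter and a principal series parameter. If $I$ is empty, the two orbits coincide and $\gamma=\delta$. Otherwise (c) says that the reflection in a noncompact simple root $\alpha$ does not change the compactness of any simple root $\beta$. That is, $\pair\beta{\alpha^\vee}$ is even. So each simple factor is compact or is $\mathfrak{so}(2k,1)$. Being split, it is $\mathfrak{sl}(2,\R)$. By (b) its root $\alpha$ is integral and nonparity for the principal series. The element $m_\alpha$ centralizes the Lie algebra, and has no common eigenvalue on the two parameters. So the coefficient is zero.
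\end{proof}

\begin{proposition}\label{p:blocks}
If $(\bB,\Phi)$ is a connected system, each nonempty $\bB_\lambda$ is a block.
\end{proposition}

\begin{proof}
The set $W\times\bB$ is a connected system for $\Delta$. It has the same $\bB_\lambda$, because $W(\lambda)\subset W(\Phi)$. So assume $\Phi=\Delta$. Consider the system of all parameters with class in $W[\lambda]$, and let $P$ be the projection onto the span of $\bB$. Lemmas \ref{l:terminal} and \ref{l:vanish} give $PD(1-P)=(1-P)DP=0$. Hence $\bB_\lambda$ is a union of blocks.

Conversely, $\gamma\prec\delta$ implies $m(\gamma,\delta)\ne0$, as one sees on a fiber $\mathbb P^1$. So integral simple reflections preserve each block. Nonintegral ones permute the blocks, since their operators come from equivalences. It follows that $W(\lambda)$ and all Cayley transforms preserve each block.
\end{proof}

\begin{theorem}\label{t:formal}
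An isomorphism of connected systems preserves the matrices $m$ and $M$. An anti-isomorphism takes each block $\bB_\lambda$ to a dual block.
\end{theorem}

\begin{proof}
For an isomorphism, apply Lemmas \ref{l:terminal} and \ref{l:vanish} to $D-D'$.

For an anti-isomorphism, define a bilinear pairing by requiring $\pair{a_\gamma}{a'_{\delta'}}$ to be $(-1)^{l(\gamma)}$ if $\gamma=\delta$, and $0$ otherwise. For each simple root, $\pair{b_\gamma}{b'_{\delta'}}$ is given by the same formula. No simple root is nonintegral, real and nonparity, since it would correspond to a nonintegral compact root. So a nonintegral $\Theta_\alpha$ permutes the $b_\gamma$ by an involution which changes length by one. By Proposition \ref{p:theta}, the adjoint of $\Theta_\alpha$ is therefore $-\Theta'_\alpha$ in the nonintegral case, and $-(v+v^{-1})-\Theta'_\alpha$ in the integral case.

Define $D^*$ by $\pair{D^*x}y=\overline{\pair x{D'y}}$. It commutes with each $\Theta_\alpha$, and its matrix entries are $\pm\overline{R'_{\delta'\gamma'}}$, with $1$ on the diagonal. The two lemmas give $D^*=D$. Hence $\pair{C_\gamma}{C'_{\delta'}}$ is invariant under $v\mapsto v^{-1}$, and by \eqref{e:triangular} it equals $\pair{a_\gamma}{a'_{\delta'}}$. At $v=1$ this says $m(\gamma,\delta)=(-1)^{l(\gamma)+l(\delta)}M(\delta',\gamma')$.
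\end{proof}

\section{Disconnected Groups}\label{s:disc}

Let $\mathfrak s_i$ be the simple ideals of the Lie algebra of $G$. Let $G_i$ be the connected cover of $S_i$ whose degree is the order of $\B$ on $\mathfrak s_i$, and put $G_d=\prod G_i$.

\begin{proposition}\label{p:structure}
There are blocks $\B_i$ of $G_i$, with stabilizers $E_i\subset E(\mathfrak s_i)$, and a central extension $F$ by $\{\pm1\}$ of a subgroup of $\prod E_i$, with the following property. The block $\B$ has the same multiplicity matrices as a genuine block of $G_d\rtimes F$ lying over $\prod\B_i$. In particular, if $E_i=1$ then $\B_i$ splits off as a direct factor.
\end{proposition}

\begin{proof}
After dividing $G$ by a finite normal subgroup which acts trivially on $\B$, we have a map $G_d\to G$. Let $F_1\subset G$ be the inverse image of $\prod E(\mathfrak s_i)$ under $\Ad$, and let $F_0$ be the kernel of $\Ad$. The map $G_d\rtimes F_1\to G$ is onto with finite kernel, so we may replace $G$ by $G_d\rtimes F_1$.

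The block lies over one orbit of pairs $(\prod\B_i,\sigma)$, with $\sigma$ an irreducible representation of $F_0$. Let $A\subset F_1/F_0$ be the stabilizer of such a pair. The obstruction to extending $\sigma$ lies in $H^2(A,\C^\times)$. As $A$ is an elementary abelian $2$-group, it comes from an extension $F$ of $A$ by $\{\pm1\}$. Tensoring with a projective extension of $\sigma$, and then inducing, gives an equivalence which preserves standard modules.
\end{proof}

Now let an elementary abelian $2$-group $E$ act on a group $G$, commuting with $\theta$, by automorphisms which are inner on $\g$. Let $\bB$ be an $E$-stable system. Assume that for $\gamma\in\bB$ the representation $\Gamma$ extends to its stabilizer in the Cartan subgroup of $G\rtimes E$. This is automatic if $|E|\le2$. The parameters of $G\rtimes E$ lying over $\bB$ form a system $\bB^+$, on which the character group $\widehat E$ acts by twisting.

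\begin{definition}
Let $(G,E,\bB)$ and $(G',E,\bB')$ be as above. An {\it equivariant duality} is a pair of anti-isomorphisms $\bB\to\bB'$ and $\bB^+\to\bB'^+$ which commute with $E$ and $\widehat E$ respectively, and preserve the relation of lying over.
\end{definition}

A product of equivariant dualities is again one.

\begin{proposition}\label{p:glue}
Given an equivariant duality, and a finite group $F$ with a homomorphism to $E$, the systems of $G\rtimes F$ and $G'\rtimes F$ lying over $\bB$ and $\bB'$ are anti-isomorphic. The bijection preserves the action of any central element of $F$ which maps trivially to $E$.
\end{proposition}

\begin{proof}
Write $E_\gamma$ and $F_\gamma$ for the stabilizers of $\gamma$. A parameter $\gamma^+$ over $\gamma$ is the same as an extension of $\Gamma$ to its stabilizer. By Clifford theory, a parameter of $G\rtimes F$ is a triple $(\gamma,\gamma^+,U)$, with $U$ an irreducible representation of $F_\gamma$, modulo the relations
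$$
(\gamma,\gamma^+\otimes\chi,U)\sim(\gamma,\gamma^+,U\otimes\chi),\qquad
(\gamma,\gamma^+,U)\sim(f\gamma,\gamma^+,{}^fU),
$$
for $\chi\in\widehat E$ and $f\in F$. The types of roots are those for $\gamma$. The cross action is on $\gamma$ and $\gamma^+$ only.

Suppose $\delta\in c^\alpha\gamma$. The extensions $\gamma^+$ and $\delta^+$ make $E_\gamma\cap E_\delta$ act, by a character $\psi$, on the one-dimensional multiplicity space which defines the Cayley transform. By Lemma \ref{l:rank1}, if $e\in E$ and $\delta\in c^\alpha(e\gamma)$, then $e$ fixes $\gamma$ or $\delta$. So Mackey's formula shows that $\delta^+\in c^\alpha\gamma^+$ if and only if $\psi$ is trivial. The same formula for $F$ shows that two classes of triples are joined by $c^\alpha$ if and only if they have representatives $(\gamma,\gamma^+,U)$ and $(\delta,\delta^+,V)$ with
$$
\delta\in c^\alpha\gamma,\qquad\delta^+\in c^\alpha\gamma^+,\qquad
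\mathrm{Hom}_{F_\gamma\cap F_\delta}(U,V)\ne0 .
$$
The last condition is symmetric in $U$ and $V$. So applying the duality to $\gamma$ and $\gamma^+$, and keeping $U$, gives an anti-isomorphism.
\end{proof}

\section{Reduction to a Subgroup}\label{s:red}

\begin{lemma}\label{l:subgroup}
Let $(\bB,\Phi)$ be a connected system with $\Phi$ a closed subsystem. Suppose that for real roots in $\Phi$, condition \eqref{e:parity} is unchanged when $d(\alpha)$ is computed in $\Phi$. Then $(\bB,\Phi)$ is isomorphic to a system of a subgroup $G_1$ with root system $\Phi$.
\end{lemma}

\begin{proof}
Fix $(H,\Gamma,\lambda,\Delta^+)\in\bB$. Let $G_{1,\C}$ be the connected subgroup of $\mathrm{Int}(\g)$ defined by $\h$ and $\Phi$, and put $G_1=\Ad^{-1}(G_{1,\C})$. This group is in Harish-Chandra's class, and its Cartan subgroups are Cartan subgroups of $G$. Extend each Borel subalgebra of $\g_1$ to one of $\g$, by $G_{1,\C}$-conjugacy from the given pair.

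Since $\Phi$ contains all imaginary roots, $\varrho$ is the same for both groups. The definitions of Section \ref{s:cross} and the hypothesis then show that the $G_1$-system generated by $(H,\Gamma,\lambda,\Phi^+)$ maps onto $\bB$, compatibly with all operations. Suppose two elements have the same image. An element of $K$ which conjugates one to the other matches their Cartan and Borel subalgebras, as does an element of $G_{1,\C}$. So it lies in $G_1$. The twist relating them lies in $R$ and is congruent modulo $\Z\Phi$ to $w\lambda-\lambda$ for some $w\in W(\Phi)$. Then $w\in W(\lambda)$, so the twist lies in $\Z\Phi$. Hence the map is injective.
\end{proof}

On a simple factor other than $G_2$, normalize $(\alpha,\alpha)=2$ for long roots. Call $\lambda$ {\it half-integral} if $2(\lambda,\alpha)\in\Z$ for all roots $\alpha$. In this case short roots are integral. If the order is two, then by \eqref{e:meta} and \eqref{e:parity} a long real or imaginary root is a Cayley root if and only if it is nonintegral.

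\begin{proposition}\label{p:reduce}
Every block has the same multiplicity matrices as a block of a subgroup for which the following hold on each simple ideal.
\begin{enumerate}
\item[(a)] If the order is two and the type is not $G_2$, then $\lambda$ is half-integral.
\item[(b)] If the order is at least two and the ideal is Hermitian and simply laced, then either some parameter has $\theta=1$, or all roots are integral and there are no Cayley roots.
\end{enumerate}
The hypothesis of Theorem \ref{t:main} is preserved.
\end{proposition}

\begin{proof}
If (a) or (b) fails on an ideal, we construct a proper subsystem $\Phi$ of its roots to which Lemma \ref{l:subgroup} applies. We keep all roots of the other ideals. The orders for $G_1$ divide those for $G$, so the result follows by Theorem \ref{t:formal} and induction on dimension.

(a) Let $\Phi=\{\alpha:2(\lambda,\alpha)\in\Z\}$. This is closed, and is unchanged by the cross action of $W(\Phi)$. By \eqref{e:meta} it contains the integral and Cayley roots. In the simply laced case it is $\theta$-stable, since $2\pair\lambda{\alpha^\vee+\theta\alpha^\vee}\in\Z$. Otherwise the ideal is split or is $\mathfrak{so}(p,q)$. On the most split Cartan subalgebra $-\theta$ is then a product of reflections in imaginary roots, so $-\theta\in W(\Phi)$ throughout the system. The parity of a long root of $\Phi$ depends only on its integrality. For a short root use \eqref{e:even}.

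(b) The real roots of any Cartan subalgebra of this ideal are mutually orthogonal. So no $\theta$-stable set of roots generates $\mathfrak{sl}(3,\R)$ or $\mathfrak{sl}(4,\R)$. Choose a parameter $\delta$ with no parity roots in the ideal. By Lemma \ref{l:rank2}(c), each integral complex root $\alpha$ is orthogonal to $\theta\alpha$. By Lemma \ref{l:rank2}(b), $\Delta(\lambda)$ is $\theta$-stable.

Let $\Phi_1$ be the union of the components of the imaginary root system which contain noncompact roots, and let $\Phi_2=\Delta(\lambda)\setminus\Phi_1$. Suppose $\alpha\in\Phi_2$ is not orthogonal to $\Phi_1$. Then $\alpha$ is complex and is not orthogonal to some noncompact $\beta$, and $\alpha,\beta,\theta\alpha$ generate $\mathfrak{sl}(4,\R)$. This is impossible, so $\Phi=\Phi_1\cup\Phi_2$ is an orthogonal union and is closed.

Let $\Sigma$ run over sets of orthogonal noncompact roots. The real roots of the iterated transform $c^\Sigma\delta$ are $\pm\Sigma$ and those of $\delta$. By Lemma \ref{l:rank2}(a) the latter remain nonparity, and the $W(\Phi)$-translates of the $c^\Sigma\delta$ form a system. The roots of $\Sigma$ satisfy \eqref{e:parity} in $\Phi$. Integral real roots do not, by \eqref{e:meta}. So Lemma \ref{l:subgroup} applies. Finally, if $\Phi$ is the whole root system then it equals $\Phi_1$ or $\Phi_2$, and (b) holds.
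\end{proof}

\section{Construction of the Dual}\label{s:dual}

We now consider the factors $(G_i,E_i,\B_i)$ of Proposition \ref{p:structure}, assuming the conclusions of Proposition \ref{p:reduce}, and we drop the subscript. We construct an equivariant duality for each. If $E=1$, a dual block is enough.

\subsection{Linear groups}

We use Vogan's theorem in the following form \cite[Sections 10--13]{V4}. A connected system of a real reductive linear group, with $\Phi=\Delta(\lambda)$, is anti-isomorphic to a connected system of a real reductive linear group whose root system is dual to $\Phi$. To make this equivariant, we encode the action of $E$ in additional simple roots.

Let $G$ have order one. Let $\bB$ be its connected system with $\Phi=\Delta(\lambda)$, and let $e_1,\dots,e_k$ be a basis of $E$. Let $e_j$ act on the $j$th factor of $PSL(2,\R)^k$ by $\mathrm{diag}(1,-1)$, and put
$$
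\mathcal G=(G\times PSL(2,\R)^k)\rtimes E .
$$
This is a real reductive linear group, because $E$ lies in a maximal split torus of the adjoint group. Let $\alpha_j$ be the new simple roots. Let $\mathbf C$ be the system lying over $\bB$ and the block of the trivial representation of $PSL(2,\R)^k$.

The elements of $\mathbf C$ with all $\alpha_j$ imaginary form a copy of $\bB$, on which $s_{\alpha_j}$ acts as $e_j$. Those with all $\alpha_j$ real form a copy of $\bB^+$. There $s_{\alpha_j}$ acts by twisting with $\sgn\,\alpha_j$, and these characters are the dual basis of $\widehat E$. Lying over is the iterated Cayley transform by the $\alpha_j$. In particular $\mathbf C$ is connected. Let $\check{\mathcal G}$ and $\check{\mathbf C}$ be given by Vogan's theorem.

The $\alpha_j$ define ideals $\mathfrak{sl}(2,\R)$ for $\check{\mathcal G}$. Let $L$ be the centralizer of a maximal split torus $A$ of their product, and put $d_j=\sgn\,\alpha_j$, a character of $L$. Let $G'=L\times\{\pm1\}$, with $e_j$ acting by $(g,z)\mapsto(g,d_j(g)z)$. The elements of $\check{\mathbf C}$ with all $\alpha_j$ real form a system $\bB'$ of genuine parameters of $G'$. Both $e_j$ and $s_{\alpha_j}$ act on it by twisting with $d_j$. The stabilizer of a parameter in $E$ centralizes its Cartan subgroup, so the extension hypothesis of Section \ref{s:disc} holds.

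By Mackey theory, an element of $\bB'^+$ is an $L$-conjugacy class of pairs $(\gamma_0,b)$. Here $\gamma_0$ is a parameter of $L_0=\bigcap\ker d_j$, and $b\in\widehat E=\{\pm1\}^k$ is translated by $L$ through the $d_j$. Now $L_0$ is the product of $A$ and the centralizer of the $k$ ideals. So the same pairs describe the elements of $\check{\mathbf C}$ with all $\alpha_j$ imaginary, with $b$ recording the signs of $k$ discrete series. Twisting by $\widehat E$ becomes the action of the $s_{\alpha_j}$, and lying over becomes the Cayley transform. Thus $\mathbf C\to\check{\mathbf C}$ restricts to an equivariant duality.

\subsection{Simply laced groups and $G_2$}\label{s:ADE}

Here $E=1$, by Lemma \ref{l:free} and the connectedness of the adjoint group of type $G_2$. If $G$ is simply laced of order two, it is an admissible cover, and \cite[Theorem 1.1]{AT} provides a dual block of a two-fold cover. If the order is larger, then $G$ is Hermitian. We show that its system is isomorphic to one of order two.

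Suppose some parameter $\gamma_0$ has $\theta=1$. Its integral roots are the compact ones, so its stabilizer is $W(\lambda)=W(\mathfrak k)$. The system consists of the $w\times c^\Sigma\gamma_0$, as in the proof of Proposition \ref{p:reduce}(b). The involution $\theta$ of such an element determines $\pm w\Sigma$. Undoing these Cayley transforms shows that the element is determined by $\theta$ and $wW(\mathfrak k)$. This description is the same for every order greater than one.

Suppose instead that all roots are integral and none is a Cayley root. The system is then a single $W$-orbit. The group $W^\theta$ is generated by real reflections, imaginary reflections, and products $s_\alpha s_{\theta\alpha}$ with $\alpha\perp\theta\alpha$ \cite[Proposition 3.12]{V4}. By Lemmas \ref{l:rank1} and \ref{l:rank2} the system is $W/W^\theta$, which depends only on $\theta$. The cocharacters of $H\cap K$ in $S$ are generated by compact coroots and sums $\alpha^\vee+\theta\alpha^\vee$ with $\alpha\perp\theta\alpha$. These give loops in $SU(2)$ or $SL(2,\C)$. So the two-fold cover of $S$ splits over $H^0$, and has a genuine parameter with the same $\theta$ and $\lambda$. That parameter has no Cayley roots either, so its system is the same.

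Now let $G$ be the two-fold cover of split $G_2$, and take $\Phi=\Delta(2\lambda)$. A real or imaginary root of $\Phi$ is a Cayley root if and only if it is nonintegral. The system contains a parameter with $\theta=-1$, so $\Phi$ is $\theta$-stable throughout. The orbit of a parameter is determined by $\theta$ and the compact roots. The split Cartan subgroup has a quaternion group of components, and the others are connected modulo $\pm1$. So a parameter is determined by $(\theta,[\lambda])$.

Let $G'$ have root system $\Phi$ and a compact Cartan subgroup with compact roots $\Delta(\lambda)$. Take a discrete series parameter of order two on each noncompact factor. These factors are covers of $SU(1,1)$, $SU(2,1)$ or split $G_2$, so its system has the same two properties. Hence $(\theta,wW(\lambda))\mapsto(-\theta,wW(\lambda))$ is an anti-isomorphism.

\subsection{Type $C_n$}\label{s:C}

Let $G$ be a connected cover of $Sp(2n,\R)$, $n\ge2$. For later use we begin with any order greater than one. The involution $\theta$ permutes the $\pm e_i$, so each coordinate is imaginary, or real, or one of a {\it pair}. A pair carries one real and one imaginary short root. Let $m_i$ be the positive rotation by $\pi$ in the $i$th factor $SL(2,\R)$, and let $m_i^2$ act by $\e(2\chi)$, where $\chi\notin\Z$. The Cartan subgroups are abelian, and we have the following facts.

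\begin{enumerate}
\item[(C1)] For an imaginary coordinate, let $o_i=\pm e_i$ be such that $2o_i$ is a root of $\mathfrak p^+$. Then $\pair\lambda{o_i}\in\chi+\Z$. The root $o_i+o_j$ is noncompact and $o_i-o_j$ is compact. The orbit is determined by $\theta$ and the $o_i$.
\item[(C2)] $\Gamma$ is determined by $\lambda$ and the values $\Gamma(m_i)=\pm\e(\chi)$ at the real coordinates. These values are unchanged by the cross action and by Cayley transforms in other coordinates. If there are $\mu$ imaginary coordinates, the Cayley transform by $2e_i$ has $\Gamma(m_i)=(-1)^\mu\e(\pair\lambda{o_i})$.
\item[(C3)] On two real coordinates, $\alpha=e_i\pm e_j$ is a parity root if and only if it is integral and $\Gamma(m_im_j^{-1})=-\e(\pair\lambda{\alpha^\vee})$.
\item[(C4)] The imaginary root of a pair is integral and noncompact. Its real root is a parity root if and only if $\lambda_i\in\pm\chi+\Z$.
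\end{enumerate}
For (C2), note that $\pair\varrho{o_i}\equiv\mu\pmod2$ when $2e_i$ is simple among the imaginary roots. The last two follow from \eqref{e:parity} and \eqref{e:even}. In (C3) we have $m_\alpha=m_im_j^{-1}$, of order two. In (C4) the elements $m_\alpha$ for the two roots of the pair differ by a generator of $\pi_1$.

Now take $\chi=\frac12$. If $E\ne1$, its generator interchanges $\mathfrak p^\pm$ and inverts each $m_i$.

Suppose $\lambda\in(\frac12+\Z)^n$. For a real coordinate define $o_i=\pm e_i$ by $\Gamma(m_i)=\e(\pair\lambda{o_i})$. The parameters are then all the data $(\theta,[\lambda],o_{\rm im},o_{\rm re})$, with the natural action of $W$, and $E$ negates all the $o_i$. Long real and imaginary roots are Cayley roots, as are both roots of a pair. On two real or two imaginary coordinates, the short Cayley roots are $\pm(o_i+o_j)$. The transform by $2e_i$ multiplies $o_i$ by $(-1)^\mu$. If its target has $r$ real coordinates, then $\mu+r\equiv n+1\pmod 2$. Therefore
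$$
(\theta,[\lambda],o_{\rm im},o_{\rm re})\mapsto(-\theta,[\lambda],o_{\rm re},(-1)^{n+1}o_{\rm im})
$$
is an anti-automorphism which commutes with $E$. This is a form of the duality of \cite{RT1}.

Suppose $\lambda\in\Z^n$. There are no imaginary coordinates. For a real coordinate write $\Gamma(m_i)=u_i\e(\lambda_i+\frac12)$ with $u_i=\pm1$. The Cayley roots are the imaginary roots of pairs, and the $e_i\pm e_j$ with $u_i\ne u_j$. Let $p$ be the number of pairs plus the number of $i$ with $u_i=1$, and let $q=n-p$. Then $p$ is constant on the connected system. The integral parameters of the linear group $Sp(p,q)$ are its orbits. They are described by the same data, with $-\theta$ in place of $\theta$, and with $u_i$ the signs of the imaginary coordinates. This is an anti-isomorphism. If $E\ne1$ then $p=q$, and $E$ acts on both sides by $u\mapsto-u$.

It remains to treat $\bB^+$ when $E\neq1$. In both cases $E$ acts freely except on the set $\mathbf Z$ of parameters all of whose coordinates are paired. So $\bB^+$ is $\bB/E$ away from $\mathbf Z$, and is a double cover over $\mathbf Z$. Each Cayley transform with an end in $\mathbf Z$ joins both points of a fiber to a single point. We therefore need only match the double covers of $\mathbf Z$ as $W$-sets.

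The stabilizer of an element of $\mathbf Z$ is generated by the reflections in the roots of the pairs, and by products $s_\alpha s_{\theta\alpha}$ which permute the pairs. By Lemmas \ref{l:rank1} and \ref{l:rank2}, the reflection in a Cayley root interchanges the two points of the fiber, and the other generators fix them. This rule is the same on both sides, so we obtain an equivariant duality.

\subsection{Type $B_n$}\label{s:B}

For $p,q\ge1$ with $p+q=2n+1$, let $G_{p,q}$ be the two-fold cover of $SO_0(p,q)$ with $K=SO(p)\times Spin(q)$. A block of order two of a cover of $Spin(p,q)$ factors to a genuine block of $G_{p,q}$, after interchanging $p$ and $q$ if necessary. Let $E$ be generated by an involution in the other component of $SO(p,q)$. It is enough to construct an equivariant duality for this $E$.

Coordinates are imaginary, real or paired, as before. Say that $i$ has class $P$ if $\lambda_i\in\frac12+\Z$, and class $Q$ if $\lambda_i\in\Z$. The classes determine $[\lambda]$. For a genuine parameter, an imaginary coordinate has class $P$ if and only if its plane in $\R^{p,q}$ is positive. Each pair has one coordinate of each class. Let $\eta=\pm1$ be the sign of the zero weight line. Let $\mu_P,\mu_Q$ and $r_P,r_Q$ count the imaginary and real coordinates of each class, and let $k$ be the number of pairs. Put $r=r_P+r_Q$. Then
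\begin{equation}\label{e:signature}
p-q=2(\mu_P-\mu_Q)+\eta .
\end{equation}
For a short real root, $\Gamma(m_\alpha)=\eta$. So if $\eta=1$, the short Cayley roots are the imaginary ones of class $Q$ and the real ones of class $P$. If $\eta=-1$ the classes are reversed. Short Cayley transforms change $\eta$, and long ones do not.

Let $\bB$ consist of all genuine parameters with class in $W[\lambda]$. Let $\overline\bB$ be the set of triples $(\theta,[\lambda],\eta)$ satisfying \eqref{e:signature} and the condition on pairs. There are two orbits over a triple if $r=0$, and one otherwise. The Cartan subgroup is generated by its identity component and the even part of a Clifford group on $r$ generators. That group has two genuine irreducible representations if $r>0$ is even, and one otherwise. Hence $\overline\bB=\bB/E$, and $E$ acts freely exactly where $r$ is even. By Clifford theory $\overline\bB=\bB^+/\widehat E$, and $\widehat E$ acts freely exactly where $r$ is odd. By \eqref{e:signature}, the parity of $r$ is determined by $\eta$.

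Define $p',q'$ by $p'+q'=2n+1$ and $p'-q'=2(r_P-r_Q)-\eta$. These numbers are constant on $\overline\bB$. If $p'q'=0$, every root is real, integral and nonparity. Then a connected system is a single parameter, and a compact group with trivial action of its stabilizer gives the equivariant duality. Otherwise
$$
(\theta,[\lambda],\eta)\mapsto(-\theta,[\lambda],-\eta)
$$
identifies $\overline\bB$ with the corresponding set for $G_{p',q'}$, and reverses Cayley transforms. It takes $r$ to $n-2k-r$.

If $n$ is even, put $G'=G_{p',q'}$. If $n$ is odd, put $G'=G_{p',q'}\rtimes\Z/2\Z$. In that case let $E$ act on $G'$ by multiplying the second coset by the central element $-1$, so that it acts on parameters by twisting. (Crofts \cite{C} observed that disconnected groups are needed in odd rank.) In either case $\bB$ and $\bB'$ have fibers of size two over the same part of $\overline\bB$, and so do $\bB^+$ and $\bB'^+$. The next lemma therefore gives an equivariant duality.

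\begin{lemma}
Let $\mathbf X$ and $\mathbf X'$ be $\bB$ and $\bB'$, or $\bB^+$ and $\bB'^+$. There is an anti-isomorphism $\mathbf X\to\mathbf X'$ over $\overline\bB$.
\end{lemma}

\begin{proof}
A short Cayley transform joins both points of a fiber of size two to a fiber of size one. So we need only consider the value of $\eta$ with fibers of size two. Over it let $\mathbf D$ be the double cover whose points are the bijections between the fibers of $\mathbf X$ and $\mathbf X'$. Both $W$ and the long Cayley transforms act on $\mathbf D$, by Lemma \ref{l:rank1}(c). We need a section compatible with them.

The stabilizer in $W$ of a triple acts trivially on its fiber in $\mathbf D$. To see this, first suppose $k=0$. The stabilizer is then generated by reflections in integral real and imaginary roots. In both $\mathbf X$ and $\mathbf X'$, such a reflection acts nontrivially on the fiber if and only if its root is a Cayley root. In general, the inverse Cayley transforms by the real roots of all the pairs commute with the stabilizer, and reduce us to $k=0$.

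So $\mathbf D$ descends to a double cover of the graph whose vertices are the $W$-orbits of triples, and whose edges are the $W$-orbits of long Cayley transforms. Put $x=\min(\mu_P,\mu_Q)$ and $y=\min(r_P,r_Q)$. The sum $N=x+y+k$ is constant, and the vertices are the lattice points with $x,y\ge0$ and $x+y\le N$. There is one edge from $(x,y)$ to $(x-1,y)$, which makes a pair from two imaginary coordinates. There is one from $(x,y)$ to $(x,y+1)$, which makes two real coordinates from a pair. A unit square comes from two roots with disjoint coordinates, so it has trivial monodromy by Lemma \ref{l:rank2}(a). The unit squares generate all cycles, so $\mathbf D$ has a section.
\end{proof}

\subsection{Type $F_4$}

Here $G$ is split and $E=1$. The {\it datum} of a parameter consists of $\theta$, $\Delta(\lambda)$ and the set of Cayley roots. The dual datum has $-\theta$ and the same two sets. The Cayley roots are the odd roots of a grading of the imaginary root system. They are also the odd roots of a grading of the real root system. This is checked in rank two: by integrality for a long $A_2$, by $m_{\alpha+\beta}=m_\alpha m_\beta$ for a short $A_2$, and by Section \ref{s:C} for $B_2$.

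A parameter is determined by its datum unless the real root system $\Delta^r$ has type $B_2$. Indeed the datum determines the orbit and $[\lambda]$. The component group of the linear Cartan subgroup is the coroot lattice of $\Delta^r$ modulo twice its coweight lattice. The commutator pairing on it is $(-1)^{(\alpha^\vee,\beta^\vee)}$. Apart from $B_2$, this group is nontrivial only for $B_3$, $C_3$ and $F_4$, where it has order $4$, $4$ and $16$. In these cases the radical of the pairing is generated by the $m_\alpha$ with $\alpha$ short, and the datum determines their values.

Call a parameter with $\Delta^r=B_2$ {\it exceptional}. Its imaginary roots generate $\mathfrak{sp}(4,\R)$. Orthogonal long roots differ by twice a short root, so all its long real and imaginary roots are nonintegral.

We next describe how a Cayley transform by $\alpha$ changes the datum. A real or imaginary root $\beta\perp\alpha$ changes type if and only if $\alpha$ and $\beta$ are both short. This follows from Lemma \ref{l:rank2}(a), Section \ref{s:C}, and the usual rule for imaginary roots.

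A grading with $\alpha$ odd is determined up to $s_\alpha$ by its restriction to $\alpha^\perp$. For if $\pair\beta{\alpha^\vee}=\pair{\beta'}{\alpha^\vee}=1$, then $\beta-\beta'$ or $\beta+\beta'-\alpha$ is zero or a root in $\alpha^\perp$. If $\pair\beta{\alpha^\vee}=2$, the same holds for $\beta-\alpha$. So the datum at one end of the transform determines the datum at the other, up to applying $s_\alpha$ to the grading of the larger system.

If $\alpha$ is short, both possibilities occur, by Lemma \ref{l:rank1}(b). If $\alpha$ is long and neither end is exceptional, the larger system is $A_1$, $A_1\times A_1$, $B_3$ or $F_4$. Then either there is no ambiguity, or a long root not orthogonal to $\alpha$ removes it. For the remaining transforms we use the following consequence of (C2).
\begin{equation}\label{e:rule}
\begin{minipage}{0.85\textwidth}
If $\gamma_2=c^{\beta'}c^{\beta}\gamma_0$ with $\beta,\beta'$ long, then a short root in their span is noncompact for $\gamma_0$ if and only if it is nonparity for $\gamma_2$.
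\end{minipage}
\end{equation}
All these rules are unchanged by passing to dual data.

Take a parameter in $\bB$ with $\theta=-1$. Let $G'$ be the real form of $F_4$ whose compact Cartan subgroup has the same grading. If some long root is odd, this form is split, and we use genuine parameters of its two-fold cover. Otherwise $\lambda$ is integral, and we use integral parameters of $F_{4(-20)}$ or the compact group. These have connected Cartan subgroups and obey the same rules. In either case $G'$ has a discrete series parameter with the dual datum.

For a nonexceptional $\gamma\in\bB$, let $\gamma'$ be the parameter with the dual datum. It exists by the rules above, because $\gamma$ is joined to the split Cartan subgroup by Cayley transforms which avoid exceptional parameters.

Let $\gamma$ be exceptional, with positive long roots $\beta_1,\beta_2$ real and $\beta_3,\beta_4$ imaginary. Put $\gamma'=c_{\beta_2}((c_{\beta_2}\gamma)')$. Rule \eqref{e:rule} for $\beta_1,\beta_2$ shows that $\gamma'$ has the datum dual to that of $\gamma$. The same rule for $\beta_2,\beta_j$ shows that $c_{\beta_j}\gamma'=(c^{\beta_j}\gamma)'$ for $j=3,4$. For $\beta_1,\beta_3$ it then shows that $c^{\beta_1}\gamma'=(c_{\beta_1}\gamma)'$.

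Thus $\gamma'$ is independent of choices, and $\gamma\mapsto\gamma'$ is injective, commutes with $W$, and reverses long Cayley transforms. It reverses the short ones as well. The short transforms of an exceptional parameter are nonexceptional, and so are determined by their data. We have therefore constructed an anti-isomorphism onto a connected system of $G'$.

\subsection{Proof of Theorem \ref{t:main}}

Apply Propositions \ref{p:reduce} and \ref{p:structure}. A factor of order at least three is Hermitian, and by hypothesis it is simply laced. So every factor has been treated above. The factors of Section \ref{s:ADE} split off and have dual blocks. For the others, take the product of the equivariant dualities, and apply Proposition \ref{p:glue} and Theorem \ref{t:formal}.

This gives a dual block for a group $(\prod G_i')\rtimes F$. Let $Z$ be the central subgroup generated by $-1\in F$ and the kernels of the two-fold covers among the $G_i'$. Modulo $Z$, each $E_i$ acts either trivially or through a maximal split torus, so the quotient is a real reductive linear group. The group $Z$ acts on the dual block by a character of order two. Dividing by its kernel gives the required two-fold cover.\qed

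\section{Example: A Block with no Dual}\label{s:example}

\subsection{The block}

Use the notation of Section \ref{s:C} with $n=2$ and $2\chi\notin\Z$. Let $s$ and $t$ be the reflections in the simple roots $e_1-e_2$ and $2e_2$, and write $\Theta_s,\Theta_t$ for their operators. Let $\gamma_0$ be a holomorphic discrete series parameter, and put
$$
\gamma_1=c^{2e_2}\gamma_0,\quad\gamma_2=s\times\gamma_1,\quad\gamma_3=c^{e_1+e_2}\gamma_0,\quad
\gamma_4=c^{2e_2}\gamma_2,\quad\gamma_5=s\times\gamma_4 .
$$
By (C2), the pair $(\Gamma(m_1),\Gamma(m_2))$ is $(\e(\lambda_1),-\e(\lambda_2))$ for $\gamma_4$, and its negative for $\gamma_5$. So $c^{e_1-e_2}\gamma_3=\{\gamma_4,\gamma_5\}$. The only other parity roots of these two are $2e_2$ for $\gamma_4$ and $2e_1$ for $\gamma_5$, which lead back to $\gamma_2$ and $\gamma_1$. Hence the six parameters form the block $\B$.

Write $a_i$ and $C_i$ for the elements attached to $\gamma_i$. Each $w\times\gamma_0$ lies on a closed orbit, so $a_{w\times\gamma_0}$ is $D$-invariant. Proposition \ref{p:theta} now gives $C_0=a_0$ and
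\begin{align*}
C_1&=\Theta_ta_{t\times\gamma_0}=a_1-va_0,\\
C_2&=\Theta_sC_1-C_0=a_2-va_1+v^2a_0,\\
C_3&=\Theta_t\Theta_sa_{st\times\gamma_0}=a_3-va_1+v^2a_0,\\
C_4&=\Theta_t\Theta_s\Theta_ta_{tst\times\gamma_0}=a_4-va_2-va_3+v^2a_1-v^3a_0,\\
C_5&=\Theta_sC_3-C_4=a_5-va_3-va_0 .
\end{align*}
A dual block would have a matrix $m$ with exactly $17$ nonzero entries. At $v=1$ it would satisfy
\begin{equation}\label{e:dualblock}
\begin{gathered}
C'_4=a'_4,\quad C'_5=a'_5,\quad C'_2=a'_2-a'_4,\quad C'_3=a'_3-a'_4-a'_5,\\
C'_1=a'_1-a'_2-a'_3+a'_4+a'_5,\quad C'_0=a'_0-a'_1-a'_5 .
\end{gathered}
\end{equation}

We need a form of the reducibility criterion of \cite{SV}.

\begin{lemma}\label{l:reducible}
If $\delta$ has a parity root, then $\pi(\delta)$ is reducible. If $\pi(\delta)$ is reducible, then after crossing some nonintegral walls which are not Cayley for $\delta$, we have $\gamma\prec\delta$ for some $\gamma$ and some simple root of $\Delta$.
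\end{lemma}

\begin{proof}
Such crossings preserve the length of $\pi(\delta)$, and $\gamma\prec\delta$ implies reducibility. Cross nonintegral complex descents for as long as possible. Unless an integral one appears, we reach a parameter whose real roots are spanned by simple roots. If it has a parity root, reflections in real nonparity simple roots produce a simple parity root. If it has none, Proposition \ref{p:blocks} for the Levi subgroup of the real roots shows that $\pi(\delta)$ is irreducible.
\end{proof}

\subsection{Proof of Theorem \ref{t:counter}}

Suppose a block $\B'$ satisfies \eqref{e:dualblock}. Apply Propositions \ref{p:reduce} and \ref{p:structure} and Lemma \ref{l:free}. Then $\B'$ is a product of blocks of connected simple groups and one further block. The simple ideals for that further block have order one, or have order two and type $B$, $C$ or $F_4$. The number of nonzero entries of $m$ is multiplicative, and $17$ is prime. So only one factor has more than one element, and we may assume it is $\B'$.

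\medskip\noindent{\it Step 1. There is a nonintegral Cayley root.}
Suppose not. Then crossing any nonintegral wall preserves \eqref{e:dualblock}. By Lemma \ref{l:reducible}, each of $\gamma_2'$ and $\gamma_3'$ has, after such crossings, a predecessor $\gamma$ for an integral simple root. This predecessor is $\gamma_4'$ or $\gamma_5'$, so $a_\gamma$ is $D$-invariant. Applying $\Theta$ gives
\begin{equation}\label{e:atom}
\sum_{\gamma\prec\eta}b_\eta=\sum_{\gamma\prec\eta}C_\eta .
\end{equation}
If there were two terms, they would lie on orbits of the same dimension, and so would be $\gamma_2'$ and $\gamma_3'$. This is impossible, because $C'_2+C'_3$ involves both $a_4'$ and $a_5'$.

So $\gamma_3'$ is a Cayley transform of both $\gamma_4'$ and $\gamma_5'$, and these two have the same $\theta$. Also $\gamma_2'$ is obtained from $\gamma_4'$ by an integral complex ascent. The same root is then an integral complex ascent for $\gamma_5'$. By \eqref{e:atom} some $\eta$ has $C_\eta=a_\eta-a_5'$ at $v=1$, contrary to \eqref{e:dualblock}.

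\medskip\noindent{\it Step 2. The possible simple ideals.}
Consider the ideal containing a nonintegral Cayley root. We use two constraints. At most six involutions $\theta$ occur in $\B'$. Moreover $\gamma_4'$ and $\gamma_5'$ have no parity roots, by Lemma \ref{l:reducible}.

{\it Hermitian simply laced, or $G_2$.} By Section \ref{s:ADE}, either the block has at most four elements, or only the parameter with $\theta=1$ has no parity root.

{\it Order two, type $C_n$ with $n\ge3$, or $F_4$.} In type $C_n$ all $2^n$ diagonal involutions occur. In type $F_4$ a compact Cartan subgroup occurs, and hence all eight classes of Cartan subgroups do.

{\it Order two, type $B_n$ or nonsplit $\mathfrak{so}(p,q)$ of type $D_n$.} In type $D_n$ there is an imaginary coordinate, so $\lambda\in\frac12\Z^n$, and pairs behave as in Section \ref{s:B}. Let the two classes have $n_P,n_Q\ge1$ coordinates. Some parameter has exactly one pair. Its $W(\lambda)$-orbit gives $2n_Pn_Q$ involutions, and the two Cayley transforms at the pair give two more. In type $B_n$ a short Cayley transform gives another. The total exceeds six except for $B_2$.

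For $B_2$ there are five involutions, so the other ideals each contribute only one. Four of the five are linked by bijective Cayley transforms, so they carry equally many parameters, necessarily one each. Then only the parameter with $\theta=1$ on this ideal has no parity root.

{\it Order two, other simply laced ideals.} Let $N$ be the number of positive nonintegral roots. They are conjugate up to sign under $W(\lambda)$. So the two $W(\lambda)$-orbits at the ends of a Cayley transform have sizes $n_0,n_1$ with $N\le n_0n_1\le9$. This excludes type $E$, where $N\ge16$. The remaining ideals are split. The parameter with $\theta=-1$ has $N$ distinct inverse Cayley transforms, so $N\le5$. Hence $\Delta(\lambda)\subset\Delta$ is $A_1\times A_1\subset A_3$ or $A_{N-1}\subset A_N$. The first gives seven involutions. The second gives $N+1$ parameters, and is treated in Step 3.

{\it Order at least three, $\mathfrak{so}(2,2n-1)$ with $n\ge3$.} If $\theta=1$ occurs, there are $3n-1\ge8$ involutions. Otherwise a nonintegral Cayley transform must join a parameter with one pair, say in the coordinates $1,2$, to a parameter $\delta$ with two real coordinates. The real root of the pair is nonparity. By Lemma \ref{l:rank2}(c), no root $e_i\pm e_j$ with $i\le2<j$ is integral. A parameter with exactly one real coordinate has an integral imaginary subsystem $B_{n-1}$, so none occurs. Hence $\delta$ has no short parity root, and $W(\lambda)$ fixes it. The block consists of $\delta$ and at most two inverse Cayley transforms.

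{\it Order at least three, $\mathfrak{sp}(2n,\R)$.} Suppose $k$ coordinates of $\lambda$ lie in $\pm\chi+\Z$. By (C1)--(C4), all nonintegral Cayley roots lie in the corresponding $C_k$, and Lemma \ref{l:subgroup} applies to $\Phi=C_k\times C_{n-k}$. As before only one factor is nontrivial, so we may assume $k=n$, and clearly $n\ge2$.

Take a parameter with the largest number $\mu$ of imaginary coordinates. By (C4) it has no pairs. If $\mu\ge2$ and $n\ge3$, there are at least $\binom n\mu+\binom n{\mu-1}+\binom n{\mu-2}\ge7$ involutions. If $\mu=n=2$, we are in the system of $\B$, where only the parameter with $\theta=1$ has no parity root. If $\mu=1$, no pairs occur. The parameter with $\theta=-1$ is then fixed by $W(\lambda)$, and the block consists of it and its $n$ inverse Cayley transforms.

\medskip\noindent{\it Step 3. The two remaining cases.}
In both cases there is one parameter $\delta$ with $\theta=-1$, and every other parameter has one positive imaginary root. We arrange the others in two chains, one of which may be empty.

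In type $A$, let $j$ be the coordinate of $\lambda$ which is not congruent to the rest. The imaginary roots are $\pm(e_i-e_j)$. The chains are $i<j$ and $i>j$, each ordered towards $j$. In type $C$ the imaginary roots are $2e_i$. The chains are $\lambda_i\in\chi+\Z$ and $\lambda_i\in-\chi+\Z$, each ordered by increasing $i$. We claim that
\begin{equation}\label{e:chain}
C_\gamma=a_\gamma-va_{\gamma^-},\qquad C_\delta=a_\delta-v\sum_{\gamma\text{ last}}a_\gamma ,
\end{equation}
where $\gamma^-$ is the preceding member of the chain (the term is omitted for the first member), and the sum is over the last members of the chains.

Crossing a nonintegral wall either preserves the chains, or moves the last member of one chain to the end of the other. By Proposition \ref{p:theta}, its operator permutes the right-hand sides of \eqref{e:chain}. By crossing such walls, each of these elements can be carried to one attached to a member of a chain, for a class $[\lambda]$ at which the other chain is empty. For such a class the first member has an irreducible standard module. Each later element is obtained from the preceding one by an integral $\Theta_\alpha$, with $\alpha$ nonparity for $\gamma^-$. So all these elements are $D$-invariant, which proves \eqref{e:chain}.

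Thus every irreducible character in the block involves at most three standard characters. But $C'_1$ involves five. This contradiction completes the proof.\qed

\begin{remark}\label{r:sp}
For a cover of $Sp(2n,\R)$ with $n>2$ and $2\chi\notin\Z$, take a parameter with two imaginary coordinates, the others being real with generic $\lambda_i$. Lemma \ref{l:subgroup} for $\Phi=C_2\times C_{n-2}$ shows that its block has the same multiplicities as $\B$. So this block has no dual either.
\end{remark}

\begin{thebibliography}{HMSW}
\bibitem[A]{A} J.~Adams, Nonlinear covers of real groups, {\it Int. Math. Res. Not.} (2004), 4031--4047.
\bibitem[AH]{AH} J.~Adams and R.~Herb, Lifting of characters for nonlinear simply laced groups, {\it Represent. Theory} 14 (2010), 70--147.
\bibitem[AT]{AT} J.~Adams and P.~Trapa, Duality for nonlinear simply laced groups, {\it Compos. Math.} 148 (2012), 931--965. References are to the 2009 version, arXiv:0905.0579.
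\bibitem[C]{C} S.~Crofts, Vogan duality for nonlinear type $B$, {\it Represent. Theory} 15 (2011), 258--306; arXiv:0908.1976.
\bibitem[DV1]{DV1} D.~Davis and K.~Vilonen, Mixed Hodge modules and real groups, arXiv:2202.08797.
\bibitem[DV2]{DV2} D.~Davis and K.~Vilonen, Unitary representations of real groups and localization theory for Hodge modules, arXiv:2309.13215.
\bibitem[HMSW]{HMSW} H.~Hecht, D.~Mili\v ci\'c, W.~Schmid and J.~Wolf, Localization and standard modules for real semisimple Lie groups I, {\it Invent. Math.} 90 (1987), 297--332.
\bibitem[K]{K} A.~Knapp, {\it Representation Theory of Semisimple Groups}, Princeton University Press, 1986.
\bibitem[LV]{LV} G.~Lusztig and D.~Vogan, Singularities of closures of $K$-orbits on flag manifolds, {\it Invent. Math.} 71 (1983), 365--379.
\bibitem[M]{M} H.~Matsumoto, Quelques remarques sur les groupes de Lie alg\'ebriques r\'eels, {\it J. Math. Soc. Japan} 16 (1964), 419--446.
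\bibitem[RT1]{RT1} D.~Renard and P.~Trapa, Irreducible genuine characters of the metaplectic group: Kazhdan--Lusztig algorithm and Vogan duality, {\it Represent. Theory} 4 (2000), 245--295.
\bibitem[RT2]{RT2} D.~Renard and P.~Trapa, Kazhdan--Lusztig algorithms for nonlinear groups and applications to Kazhdan--Patterson lifting, {\it Amer. J. Math.} 127 (2005), 911--971.
\bibitem[SV]{SV} B.~Speh and D.~Vogan, Reducibility of generalized principal series representations, {\it Acta Math.} 145 (1980), 227--299.
\bibitem[V1]{V1} D.~Vogan, Irreducible characters of semisimple Lie groups I, {\it Duke Math. J.} 46 (1979), 61--108.
\bibitem[V2]{V2} D.~Vogan, {\it Representations of Real Reductive Lie Groups}, Birkh\"auser, 1981.
\bibitem[V3]{V3} D.~Vogan, Irreducible characters of semisimple Lie groups III, {\it Invent. Math.} 71 (1983), 381--417.
\bibitem[V4]{V4} D.~Vogan, Irreducible characters of semisimple Lie groups IV, {\it Duke Math. J.} 49 (1982), 943--1073.
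\end{thebibliography}

\end{document}
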